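\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wh}{\widehat}
\newcommand{\g}{\mathfrak g}

\title{Continuous Tensor Operations on Representations of Free and Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Abstract: We show that continuous operations on tuples of invertible matrices that respect intertwinings and tensor products are algebraic and defined over $\Z$. We deduce that the continuous tensor symmetries of the representations of a closed surface group of genus at least three act on characters by mapping classes.

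\section{Introduction}

How much of a discrete group can be seen in its finite dimensional representations? A compact group can be rebuilt from its representations and their tensor products, by Tannaka duality. For a finitely generated group $\Gamma$, the same construction yields the pro-algebraic completion, which is usually far larger than $\Gamma$. Some further structure is needed to cut it down.

One possibility is topology. H.~Chu \cite{chu} considered those tensor automorphisms of the forgetful functor on unitary representations that depend continuously on the representation, and asked whether they recover the free group on two generators. A.~Thom \cite{thom} showed that they do not: there are non-trivial words that converge to the identity uniformly on the unitary representations of each dimension.

A second possibility is arithmetic. A.~Grothendieck \cite{gro} used representations over rings such as $\Z$, and A.~Lubotzky \cite{lub} related the resulting duality to the congruence subgroup problem.

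In this paper we keep Chu's continuity, but use all complex representations. We shall see that for free groups the topology then forces the arithmetic.

Let $R_n(\Gamma)=\Hom(\Gamma,\GL_n(\C))$, with the topology of pointwise convergence. For representations $\rho,\sigma$ and a rectangular matrix $T$, we write $T\rho=\sigma T$ if $T\rho(\gamma)=\sigma(\gamma)T$ for all $\gamma\in\Gamma$.

\begin{definition}\label{defop}
An operation on $\Gamma$ is a family of continuous maps $\Theta:R_n(\Gamma)\to\GL_n(\C)$, $n\ge1$, such that:

(i) If $T\rho=\sigma T$, then $T\Theta(\rho)=\Theta(\sigma)T$.

(ii) $\Theta(\rho\otimes\sigma)=\Theta(\rho)\otimes\Theta(\sigma)$.
\end{definition}

The operations form a group $\Op(\Gamma)$, and each $\gamma\in\Gamma$ defines one by evaluation. For the free group $F_d$ we have $R_n(F_d)=\GL_n(\C)^d$, and (i) says that $\Theta$ is an nc-function in the sense of \cite{kvv}. Such functions are holomorphic under very weak regularity assumptions \cite{hkm,kvv,am}, but in general they are transcendental.

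An element $w$ of the profinite completion $\wh F_d$ can be evaluated at any $d$-tuple in a finite group. Let $\mathcal O_n$ be the ring of polynomials with integer coefficients in the entries and the inverse determinants of $d$ matrices of size $n$. Our first theorem characterizes the operations on $F_d$.

\begin{theorem}\label{thmA}
For each $n$, let $\Theta_n$ be a map from $\GL_n(\C)^d$ to $M_n(\C)$. The following are equivalent:

(i) The family $(\Theta_n)$ is an operation on $F_d$.

(ii) The entries of each $\Theta_n$ belong to $\mathcal O_n$, and there is $w\in\wh F_d$ such that $\Theta_n(X)=w(X)$ for every $n$, every finite field $k$ and every $X\in\GL_n(k)^d$.

\noindent When they hold, $w$ and $(\Theta_n)$ determine each other.
\end{theorem}

Next we turn to symmetries of the whole system of representations.

\begin{definition}
A symmetry of $\Gamma$ is a family of homeomorphisms $\Phi:R_n(\Gamma)\to R_n(\Gamma)$, $n\geq1$, such that $\Phi(\rho\otimes\sigma)=\Phi(\rho)\otimes\Phi(\sigma)$, and such that $T\rho=\sigma T$ if and only if $T\Phi(\rho)=\Phi(\sigma)T$.
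\end{definition}

Each automorphism $\alpha$ of $\Gamma$ gives the symmetry $\rho\mapsto\rho\circ\alpha$. For surface groups, these account for every possible action on characters.

\begin{theorem}\label{thmB}
Let $\pi$ be the fundamental group of a closed orientable surface of genus $g\ge3$, and let $\Phi$ be a symmetry of $\pi$. Then there is $\alpha\in\Aut(\pi)$, unique up to inner automorphisms, such that
\[
\tr\Phi(\rho)(\gamma)=\tr\rho(\alpha(\gamma))
\]
for all $n$, all $\rho\in R_n(\pi)$ and all $\gamma\in\pi$. In particular, $\Phi(\rho)$ is isomorphic to $\rho\circ\alpha$ whenever $\rho$ is semisimple.
\end{theorem}

The closest earlier result is that of J.~March\'e and C.-L.~Simon \cite{ms}, who determined the \emph{algebraic} automorphisms of the $\SL_2(\C)$ character variety. We shall use it, once we have proved algebraicity. Continuity cannot be dropped from Theorem~\ref{thmB}: C.~Simpson's action of $\C^*$ \cite{si92} gives tensor autoequivalences that even induce homeomorphisms of the character varieties, and these are not mapping classes.

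We have not seen the questions answered by these two theorems posed in print in this form. We also stress that Theorem~\ref{thmA} falls short of a duality theorem. It reduces the complex analogue of Chu's question to the following arithmetic one, which we leave open.

\begin{question}
Must an element $w\in\wh F_d$ as in Theorem~\ref{thmA}(ii) belong to $F_d$?
\end{question}

\section{Operations are holomorphic}

Throughout, groups are finitely generated. By (i) of Definition~\ref{defop}, an operation $\Theta$ respects direct sums and similarities, so it can be applied to a representation on any finite dimensional vector space. It is a tensor automorphism of the forgetful functor, so by Tannaka duality \cite[Section 2]{dm},
\begin{equation}\label{eqzar}
\Theta(\rho)\text{ lies in the Zariski closure of }\rho(\Gamma).
\end{equation}
Applying this to direct sums of representations with finite image, we get a unique $\wh\Theta\in\wh\Gamma$ such that $\Theta(\rho)=\rho(\wh\Theta)$ whenever $\rho(\Gamma)$ is finite.

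If $h:\Gamma\to\Delta$ is a homomorphism, then $(h_*\Theta)(\sigma):=\Theta(\sigma\circ h)$ is an operation on $\Delta$. The corresponding element of $\wh\Delta$ is $\wh h(\wh\Theta)$.

\begin{lemma}\label{lemsub}
Let $H$ have finite index in $\Gamma$. To each $\Theta\in\Op(\Gamma)$ with $\wh\Theta\in\wh H$ one can assign $\Theta_H\in\Op(H)$ so that $\Theta_H(\rho|_H)=\Theta(\rho)$ for all $\rho$, and $\wh{\Theta_H}=\wh\Theta$. The assignment is a homomorphism.
\end{lemma}

\begin{proof}
Let $\sigma$ be a representation of $H$ on $V$, and let $\Ind\,\sigma$ be the induced representation on $\C\Gamma\otimes_HV$. Consider $\Ind\,\sigma\oplus\C[\Gamma/H]$. The Zariski closure of the image of $\Gamma$ is a finite union of cosets of the closure of the image of $H$, and these cosets are distinguished by where they send $H\in\Gamma/H$. As $\wh\Theta\in\wh H$, it follows from \eqref{eqzar} that $\Theta(\Ind\,\sigma)$ lies in the closure of the image of $H$. So it preserves $1\otimes V$, and we let $\Theta_H(\sigma)$ be its restriction to this subspace.

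Induction is continuous and functorial, so $\Theta_H$ is continuous and preserves intertwinings. The natural map $\Ind(\rho|_H)\to\rho$ shows that $\Theta_H(\rho|_H)=\Theta(\rho)$. Since $\sigma_1\otimes\sigma_2$ is a subrepresentation of $(\Ind\,\sigma_1\otimes\Ind\,\sigma_2)|_H$, it follows that $\Theta_H$ respects tensor products. The remaining assertions are immediate from the definition.
\end{proof}

The next lemma uses the standard device of nc-function theory, in which a difference quotient is realized inside a larger representation; see \cite{hkm}, \cite{kvv} and \cite[Lemma 3.1]{am}.

\begin{lemma}\label{lemjet}
Let $\rho_t\in R_n(\Gamma)$ depend holomorphically on $t$ in a polydisk about $0\in\C^N$, and let $\Theta\in\Op(\Gamma)$. Then $\Theta(\rho_t)$ is holomorphic in $t$.

Moreover, let $A=\C[t]/(t_1^k,\dots,t_N^k)$, and let $\Gamma$ act on $A^n$ through the Taylor expansion of $\rho_t$. Then the value of $\Theta$ at this representation is multiplication by the Taylor expansion of $\Theta(\rho_t)$.
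\end{lemma}

\begin{proof}
Let $p=(p_1,\dots,p_N)$ be monic polynomials of degree $k$, with the roots of $p_j$ in the $j^{\rm th}$ disk. Put $A_p=\C[t]/(p_1(t_1),\dots,p_N(t_N))$, and identify it with $\C^{k^N}$ by the monomial basis. A holomorphic function $u$ has a remainder $[u]_p\in A_p$, which depends continuously on $p$ by Cauchy's formula. So $[\rho_t]_p$ is a representation on $A_p^n$ that depends continuously on $p$.

If all the roots are simple, this representation is the direct sum of the $\rho_z$, where $z$ runs over the grid of roots. Therefore $\Theta([\rho_t]_p)$ is multiplication by the polynomial that interpolates the values $\Theta(\rho_z)$.

Take $N=1$ and $p=(t-z)(t-z')$. The coefficient of $t$ in the interpolating polynomial is
\[
\frac{\Theta(\rho_{z'})-\Theta(\rho_z)}{z'-z},
\]
and it has a limit as $z'\to z$ because $\Theta$ is continuous on $R_{2n}(\Gamma)$. So in general $\Theta(\rho_t)$ is continuous and separately holomorphic, hence holomorphic.

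Now $\Theta([\rho_t]_p)=[\Theta(\rho_t)]_p$ when the roots are simple, and so for all $p$ by continuity. Take $p_j=t_j^k$.
\end{proof}

Nothing so far suggests integrality, and for general groups there is none. Let $z$ generate the center of the integer Heisenberg group. If $\rho$ has dimension $n$, then $\rho(z)$ has determinant $1$ on each of its generalized eigenspaces, so $\rho(z)^{n!}$ is unipotent. For every $s\in\C$, the formula $\exp\big(\tfrac{s}{n!}\log\rho(z)^{n!}\big)$ then defines an operation.

\section{Unipotent representations}

A representation $\sigma:\Gamma\to\GL_n(\Z)$ extends continuously to a map $\wh\Gamma\to\GL_n(\wh\Z)$. So we have two matrices, the complex matrix $\Theta(\sigma)$ and the profinite matrix $\sigma(\wh\Theta)$, and we want to compare them.

Let $\mathcal P(\Gamma)$ be the rational vector space of functions $p=\ell\circ\sigma$ on $\Gamma$, where $\sigma$ is such a representation and $\ell$ is a linear functional with rational coefficients. Define
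\[
p(\Theta)=\ell(\Theta(\sigma))\in\C,\qquad p(\wh\Theta)=\ell(\sigma(\wh\Theta))\in\Q\otimes\wh\Z .
\]
By \eqref{eqzar}, applied to direct sums, $p(\Theta)$ depends only on the function $p$. The same is true of $p(\wh\Theta)$, by continuity.

\begin{definition}
We call $p\in\mathcal P(\Gamma)$ good if, for every $\Theta\in\Op(\Gamma)$, the number $p(\Theta)$ is rational and equals $p(\wh\Theta)$.
\end{definition}

The good functions form a rational vector space. The pull-back of a good function by a homomorphism is good. If $p$ is good and integer valued, then $p(\Theta)\in\Q\cap\wh\Z=\Z$.

The following proposition is the heart of the paper. The idea is that a unipotent representation of size $k+1$ is a derivative of a triangular family of size $k$, and that at roots of unity this family is virtually unipotent of size $k$.

\begin{prop}\label{propuni}
Let $F$ be free and let $\sigma:F\to\GL_n(\Z)$ be a representation. Suppose there are $k\ge1$ and a subgroup $H$ of finite index such that
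\begin{equation}\label{equni}
(\sigma(h_1)-1)\cdots(\sigma(h_k)-1)=0\qquad\text{for all }h_1,\dots,h_k\in H .
\end{equation}
Then every entry of $\sigma$ is good.
\end{prop}

\begin{proof}
We use induction on $k$, for all free groups at once. If $k=1$ then $\sigma$ has finite image, and the claim is the definition of $\wh\Theta$. Assume the result for $k$, and let $\sigma$ satisfy \eqref{equni} with $k+1$ factors.

(Reduction) Given $\Theta$, choose $\gamma\in F$ with $\gamma^{-1}\wh\Theta\in\wh H$. It is enough to treat $\gamma^{-1}\Theta$, so by Lemma~\ref{lemsub} we can assume that $H=F$.

Let $x_1,\dots,x_d$ be a basis of $F$. For $\mathbf i=(i_1,\dots,i_m)$, let $c_{\mathbf i}(\gamma)$ be the coefficient of $X_{i_1}\cdots X_{i_m}$ in the image of $\gamma$ under the Magnus expansion $x_i\mapsto1+X_i$. Each entry of $\sigma$ is an integer combination of the $c_{\mathbf i}$ with $m\le k$. Moreover $c_{\mathbf i}$ is the $(0,m)$ entry of the representation $u_{\mathbf i}$ on $\Z e_0\oplus\dots\oplus\Z e_m$ given by
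\[
u_{\mathbf i}(x_i)=1+\sum_{j=1}^m\delta_{i,i_j}E_{j-1,j}.
\]
If $m<k$, then $c_{\mathbf i}$ is good by the inductive hypothesis. So let $m=k$.

(A triangular family) Define $\tau:F\to\GL_k(\Z[T^{\pm1}])$, in the basis $e_1,\dots,e_k$, by
\[
\tau(x_i)=1+\delta_{i,i_1}(T-1)E_{11}+\sum_{j=2}^k\delta_{i,i_j}E_{j-1,j}.
\]
Write $\tau_z$ for its specialization at $z\in\C^*$. By Lemma~\ref{lemjet} there is a Laurent expansion
\[
\Theta(\tau_z)=\sum_{j\in\Z}A_jz^j,\qquad\sum_j\|A_j\|<\infty .
\]

Let $\tau^{(q)}$ be the reduction of $\tau$ modulo $T^q-1$, regarded as an integer representation of dimension $kq$. The elements in which $x_{i_1}$ has exponent sum divisible by $q$ act by unitriangular $k$-by-$k$ matrices over $\Z[T]/(T^q-1)$. So the inductive hypothesis applies to $\tau^{(q)}$.

Over $\C$, the representation $\tau^{(q)}$ is the direct sum of the $\tau_\zeta$ with $\zeta^q=1$. Hence $\Theta(\tau^{(q)})$ is multiplication by
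\[
\sum_{a=0}^{q-1}\Big(\sum_{j\equiv a\ (\mathrm{mod}\ q)}A_j\Big)T^a .
\]
All the inner sums are therefore integer matrices. Letting $q\to\infty$, we find that each $A_j$ is an integer matrix. As $A_j\to0$, the series $P=\sum A_jT^j$ is a Laurent polynomial over $\Z$.

The inductive hypothesis also says that $P$ agrees with $\tau(\wh\Theta)$ modulo the ideal $(q,T^q-1)$. This ideal is contained in $(q,(T-1)^2)$, so for every $q$,
\begin{equation}\label{eqcong}
P\equiv\tau(\wh\Theta)\quad\text{modulo }(q,(T-1)^2).
\end{equation}

(Differentiation) Let $\tau'$ be the reduction of $\tau$ modulo $(T-1)^2$. By Lemma~\ref{lemjet}, $\Theta(\tau')$ is multiplication by $P$. So it is an integer matrix, and by \eqref{eqcong} it equals $\tau'(\wh\Theta)$. Thus the entries of $\tau'$ are good.

Put $e_0=(T-1)e_1$. The span of $e_0,\dots,e_k$ is invariant under $\tau'$, and the action on it is exactly $u_{\mathbf i}$. So $c_{\mathbf i}$ is good.
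\end{proof}

\section{Integer power series}

The following lemma is a several variable form of a theorem of G.~P\'olya \cite{pol}. The proof is his Hankel determinant argument, run with parameters.

\begin{lemma}\label{lempol}
Let $D\in\C[t_1,\dots,t_N]$ satisfy $D(0)=1$. Suppose $u$ is holomorphic on $\{D\ne0\}$ and its Taylor coefficients at $0$ are integers. Then $u\in\C[t,1/D]$.
\end{lemma}

\begin{proof}
Write $u=\sum u_j$, with $u_j$ homogeneous of degree $j$, and put
\[
H_k=\det(u_{i+j})_{0\le i,j<k}\in\Z[t].
\]
Let $m=\deg D+1$. For $a$ in the unit torus $\mathbb T^N$, the polynomial $P_a(z)=z^mD(a/z)$ is monic of degree $m$ and vanishes at $0$. Off its zeros, the function $g_a(z)=u(a/z)/z$ is holomorphic, and near infinity it equals $\sum u_j(a)z^{-j-1}$.

The zeros of $P_a$ are bounded uniformly in $a$. Let $C_a$ be the boundary of the union of the disks of radius $\delta$ about them. If $\delta$ is small, there is $\varepsilon<1$ such that $\delta^m\le|P_a|\le\varepsilon$ on $C_a$ for all $a$. By compactness, $g_a$ is bounded on $C_a$ uniformly in $a$. The length of $C_a$ is at most $2\pi m\delta$.

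The polynomial $q_i=z^{i-m\lfloor i/m\rfloor}P_a^{\lfloor i/m\rfloor}$ is monic of degree $i$. So row and column operations give
\[
H_k(a)=\det\Big(\frac1{2\pi\sqrt{-1}}\oint_{C_a}q_iq_jg_a\,dz\Big)_{0\le i,j<k}.
\]
The $(i,j)$ entry is at most $M\varepsilon^{\lfloor i/m\rfloor+\lfloor j/m\rfloor}$ in modulus, with $M$ independent of $a,i,j$. Therefore
\[
\sup_{\mathbb T^N}|H_k|\le k!\,M^k\,\varepsilon^{k(k-1)/m-2k},
\]
which tends to $0$. A polynomial over $\Z$ whose supremum on $\mathbb T^N$ is less than $1$ is zero. So $H_k=0$ for all large $k$.

By Kronecker's theorem, $u(\lambda t)=\sum u_j(t)\lambda^j$ is a rational function of $\lambda$ over the field $\Q(t)$. Specializing $\lambda$ generically, we see that $u$ is rational. It has no poles on $\{D\neq0\}$, so it lies in $\C[t,1/D]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
(i) $\Rightarrow$ (ii). Let $t=(t^1,\dots,t^d)$ be a tuple of $n$-by-$n$ matrices of variables. Put $\rho_t(x_i)=1+t^i$ and $D=\prod_i\det(1+t^i)$. The Taylor truncations of $\rho_t$ are unipotent integer representations. By Lemma~\ref{lemjet} and Proposition~\ref{propuni}, the Taylor coefficients of $\Theta(\rho_t)$ are integers.

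By Lemma~\ref{lempol}, $D^m\Theta(\rho_t)$ is a polynomial for some $m$, and its coefficients are integers. So the entries of $\Theta_n$ are in $\mathcal O_n$.

Let $w=\wh\Theta$, and let $\rho:F_d\to\GL_n(k)$ be a representation over a finite field. Let $H$ be its kernel, with basis $h_1,\dots,h_e$, and choose $\gamma\in F_d$ with $\gamma^{-1}w\in\wh H$. What we have just proved applies to $\Theta'=(\gamma^{-1}\Theta)_H$. The identity
\[
\Theta_n(X)=\gamma(X)\,\Theta'_n(h_1(X),\dots,h_e(X))
\]
holds over $\C$, and hence over $\mathcal O_n$. Evaluate it at $\rho$. Since $\Theta_n'(1,\dots,1)=1$, we get $\Theta_n(\rho)=\rho(\gamma)=\rho(w)$.

(ii) $\Rightarrow$ (i). An element of a finitely generated commutative ring is nilpotent if it vanishes at every point over a finite field, and is a unit if it vanishes at no such point. So $\det\Theta_n$ is a unit, and $\Theta(X\otimes Y)=\Theta(X)\otimes\Theta(Y)$. The same principle applies to $T\Theta(X)-\Theta(Y)T$ on the scheme defined by $TX=YT$, and gives (i) of Definition~\ref{defop}.

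This principle also shows that $w$ determines $(\Theta_n)$. The converse holds because every finite group embeds in some $\GL_n(k)$.
\end{proof}

\section{Surface groups}

Let
\[
\pi=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle,\qquad g\ge3,
\]
where $[a,b]=aba^{-1}b^{-1}$. Define $f:\pi\to F_g$ by $f(a_i)=x_i$ and $f(b_i)=1$. Let $G$ be $\GL_n(\C)$ or $\SL_2(\C)$, with Lie algebra $\g$.

Let $\beta\in\Aut(\pi)$ and put $c=\beta(a_1)$. Given $\rho\in\Hom(\pi,G)$ and $z\in G$ commuting with $\rho(c)$, the \emph{twist of $\rho$ along $c$ by $z$} is the representation that sends $\beta(b_1)$ to $\rho(\beta(b_1))z$ and agrees with $\rho$ on the images under $\beta$ of the other generators. If $z=\rho(c)^m$ with $m\in\Z$, the twist is $\rho$ composed with an automorphism of $\pi$, namely a power of a Dehn twist.

We shall need the following known facts.

\medskip

(S1) The variety $\Hom(\pi,G)$ is irreducible \cite{rbc} and normal \cite[Section 11]{si94}. (Normality for $\SL_2$ follows from that for $\GL_2$, as $\Hom(\pi,\SL_2)\times(\C^*)^{2g}$ is an \'etale cover of $\Hom(\pi,\GL_2)$.) At an irreducible $\rho$ it is smooth, with tangent space $Z^1(\pi,\g)$. The cup product and the trace define a non-degenerate skew form $\omega$ on $H^1(\pi,\g)$ \cite{go84}.

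(S2) Let $\zeta\in\g$ commute with $\rho(c)$, and let $v_{c,\zeta}$ be the derivative at $s=0$ of the twist by $e^{s\zeta}$. Then $\omega(v_{c,\zeta},\eta)=\pm\tr(\zeta\,\eta(c))$ for every cocycle $\eta$ \cite{go86}.

(S3) For every $\theta\in\Aut(F_g)$ there is $\beta\in\Aut(\pi)$ with $f\circ\beta=\theta\circ f$ \cite{grif}. So every primitive element of $F_g$ is $f(c)$ for some $c$ as above.

(S4) Every algebraic automorphism of the $\SL_2(\C)$ character variety of $\pi$ acts on trace functions by $\tr_\gamma\mapsto\epsilon(\gamma)\tr_{\varphi(\gamma)}$, for some $\varphi\in\Aut(\pi)$ and $\epsilon\in\Hom(\pi,\{\pm1\})$ \cite{ms}.

(S5) There is a faithful $\rho:\pi\to\SL_2(\R)$ whose image in $\mathrm{PGL}_2(\R)$ is a maximal discrete subgroup. Indeed, a generic point of Teichm\"uller space is maximal in $\mathrm{PSL}_2(\R)$ \cite{green}, and has no anticonformal automorphism.

\medskip

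The use of twists to span tangent spaces goes back to W.~Goldman and E.~Xia \cite{gx}. We need the following version.

\begin{lemma}\label{lemspan}
Let $\sigma\in\Hom(F_g,G)$, and assume that $\sigma(x_2),\dots,\sigma(x_g)$ generate the full matrix algebra. Put $\rho=\sigma\circ f$. Then $Z^1(\pi,\g)$ is spanned by $f^*Z^1(F_g,\g)$ and the cocycles $v_{c,\zeta}$, where $f(c)$ is primitive and
\[
\zeta=\rho(c)\pm\rho(c)^{-1}\ \text{ if }G=\GL_n(\C),\qquad
\zeta=\rho(c)-\rho(c)^{-1}\ \text{ if }G=\SL_2(\C).
\]
\end{lemma}

\begin{proof}
The subspace $L=f^*H^1(F_g,\g)$ is isotropic because $H^2(F_g,\C)=0$, and it has half the dimension of $H^1(\pi,\g)$. So it is Lagrangian. A class orthogonal to all the listed cocycles therefore comes from some $\eta\in Z^1(F_g,\g)$. We must show that $\eta$ is a coboundary.

Put $\partial(w)=\eta(w)\sigma(w)$, and extend linearly to a derivation from $\C F_g$ to the matrix algebra. By (S2) and (S3), $\tr\partial(w)=0$ for every primitive $w$.

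Let $B$ be the group algebra of $\langle x_2,\dots,x_g\rangle$. Since $x_1u$ is primitive for every word $u$ in $x_2,\dots,x_g$, we get
\begin{equation}\label{eqder}
\tr(\partial(x_1)\sigma(u))+\tr(\sigma(x_1)\partial(u))=0\qquad\text{for all }u\in B .
\end{equation}
The set $\partial(B\cap\ker\sigma)$ is an ideal in the matrix algebra. By \eqref{eqder} it is annihilated by $\tr(\sigma(x_1)\,\cdot\,)$, so it is zero. Hence $\partial|_B$ descends to a derivation of the matrix algebra, which is inner.

Subtracting an inner derivation, we can assume that $\partial|_B=0$. Then \eqref{eqder} gives $\partial(x_1)=0$.
\end{proof}

\begin{prop}\label{propreg}
If $\Theta\in\Op(\pi)$, then $\tr\Theta$ is a regular function on the variety $V=\Hom(\pi,\SL_2(\C))$.
\end{prop}

\begin{proof}
(A rational family) Start with $\sigma\circ f$, where
\[
\sigma(x_i)=\begin{bmatrix}1+p_i&q_i\\ r_i&(1+q_ir_i)/(1+p_i)\end{bmatrix}.
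\]
Twist successively along $c_1,\dots,c_N$. At the $j^{\rm th}$ step, if $C$ is the value at $c_j$ of the current representation, twist by
\begin{equation}\label{eqcay}
z=(1+s_j\zeta)(1-s_j\zeta)^{-1},\qquad\zeta=C-C^{-1}.
\end{equation}
Since $\tr\zeta=0$, both $1+s_j\zeta$ and $1-s_j\zeta$ have determinant $1+s_j^2\det\zeta$. So $\det z=1$.

Let $t$ denote all the variables $p_i,q_i,r_i,s_j$. We obtain a representation $\rho_t$ into $\SL_2(\Z[t,1/D])$, for some $D\in\Z[t]$ with $D(0)=1$, and $\rho_0$ is trivial. By Lemma~\ref{lemspan}, we can choose the $c_j$ so that $t\mapsto\rho_t$ is a submersion somewhere. It is then a dominant morphism from $U=\{D\ne0\}$ to $V$.

\medskip

Claim: Every Taylor coefficient of every entry of $\rho_t(\gamma)$ is a good function of $\gamma$.

\medskip

For $\sigma\circ f$ this follows from Proposition~\ref{propuni}. Suppose it holds for a family $\rho$ over $\Z[[t]]$ that is trivial at $t=0$. We show that it holds after the twist \eqref{eqcay} along $c$, with a new variable $s$.

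Let $X=\log\rho(c)$. This is a traceless matrix over $\Q[[t]]$ that vanishes at $t=0$. For an indeterminate $\mu$, let $\rho^{(\mu)}$ be the twist of $\rho$ by $e^{\mu X}$. The coefficient of a monomial $t^a$ in $\rho^{(\mu)}(\gamma)$ is a polynomial in $\mu$ of degree at most $|a|$.

When $\mu$ is an integer, $\rho^{(\mu)}$ is $\rho$ composed with an automorphism, so its coefficients are good. By Lagrange interpolation, the coefficient of each $t^a\mu^j$ is good.

Now $\zeta=2\sinh X$, so $\log z=2\operatorname{artanh}(2s\sinh X)$ is an odd power series in $X$ with coefficients in $\Q[s]$. As $X^2$ is scalar, $\log z=\mu(t,s)X$ for some $\mu(t,s)\in\Q[[t,s]]$. Substitute this series for $\mu$. Each coefficient of the twisted family becomes a finite rational combination of good functions, and the claim follows.

\medskip

(Regularity) The coefficients in the claim are integer valued. So by Lemma~\ref{lemjet}, $\tr\Theta(\rho_t)$ has integer Taylor coefficients, and by Lemma~\ref{lempol} it is regular on $U$.

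The graph of $\tr\Theta$ over the image of $U$ is therefore an irreducible constructible set. That image is dense in $V$ and $\tr\Theta$ is continuous, so the closure of this set is the whole graph. Thus the graph is an irreducible variety that projects bijectively onto the normal variety $V$. By Zariski's main theorem, the projection is an isomorphism.
\end{proof}

\begin{prop}\label{propdense}
Let $\Theta_1,\Theta_2\in\Op(\pi)$. If $\tr\Theta_1(\rho)=\tr\Theta_2(\rho)$ for every $\rho\in R_n(\pi)$ that factors through a free group, then this holds for every $\rho\in R_n(\pi)$.
\end{prop}

\begin{proof}
Let $Y$ be the closure of the set of unitary representations in $R_n(\pi)$ that factor through free groups. It is invariant under $\Aut(\pi)$, and the two traces agree on it.

Start with $\sigma\circ f$, where $\sigma\in U(n)^g$, and twist successively along $c_1,\dots,c_N$, with each $f(c_j)$ primitive. At the $j^{\rm th}$ step, if $C$ is the current value at $c_j$, twist by $e^{s_j\zeta}$. Here $s_j\in\R$, and $\zeta$ is either $C-C^{-1}$ or $i(C+C^{-1})$. After $j$ steps we have a real analytic map
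\[
\psi_j:U(n)^g\times\R^j\to\Hom(\pi,U(n)).
\]

We claim that $\psi_j$ takes values in $Y$. This is clear for $j=0$; assume it for $j-1$. The value $C$ of $\psi_{j-1}$ at $c_j$ ranges over all of $U(n)$ already when $s=0$, because $f(c_j)$ is primitive. So each multiplicative relation among the eigenvalues of $C$ holds only on a proper analytic subset of the parameters. By Baire's theorem, for a dense set of parameters the powers of $C$ are dense in a maximal torus.

For these parameters, $e^{s_j\zeta}$ is a limit of powers of $C$, so the twisted representation lies in $Y$. The claim follows by continuity.

By Lemma~\ref{lemspan}, we can choose the twists so that the image of $\psi_N$ contains a neighborhood in $\Hom(\pi,U(n))$ of an irreducible representation. This neighborhood is a totally real submanifold of maximal dimension in the complex manifold of irreducible representations. By (S1) that manifold is connected and dense in $R_n(\pi)$, and by Lemma~\ref{lemjet} the function $\tr\Theta_1-\tr\Theta_2$ is holomorphic on it. So this function vanishes identically.
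\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For $\gamma\in\pi$, the map $\Phi^\gamma:\rho\mapsto\Phi(\rho)(\gamma)$ is an operation. The homomorphism $\gamma\mapsto\wh{\Phi^\gamma}$ extends to an endomorphism $\wh\Phi$ of $\wh\pi$, and $\Phi(\rho)=\rho\circ\wh\Phi$ when $\rho$ has finite image. Applying the same construction to $\Phi^{-1}$ shows that $\wh\Phi$ is an automorphism.

(Finite covers) Let $H$ be the intersection of all subgroups of $\pi$ of index at most $k$. It is a surface group of genus at least $3$, and $\wh\Phi(\wh H)=\wh H$. By Lemma~\ref{lemsub}, the formula
\[
\Phi_H(\sigma)(h)=(\Phi^h)_H(\sigma)
\]
defines a map $\Phi_H$ on the representations of $H$, with $\Phi_H(\rho|_H)=\Phi(\rho)|_H$. Every $\sigma$ is a subrepresentation of $(\Ind\,\sigma)|_H$, so $(\Phi^{-1})_H$ is the inverse of $\Phi_H$.

By \eqref{eqzar}, both maps preserve $\Hom(H,\SL_2(\C))$. By Proposition~\ref{propreg}, they induce mutually inverse morphisms of its character variety. So (S4) applies, and the sign character is trivial because $\Phi_H$ fixes the trivial representation. We get $\varphi_H\in\Aut(H)$ with
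\begin{equation}\label{eqms}
\tr\Phi_H(\sigma)(h)=\tr\sigma(\varphi_H(h)),\qquad\sigma\in\Hom(H,\SL_2(\C)),\ h\in H.
\end{equation}
Let $\alpha=\varphi_\pi$. Replacing $\Phi$ by $\rho\mapsto\Phi(\rho\circ\alpha^{-1})$, we can assume that $\alpha$ is the identity. We must show that $\Phi$ now fixes all characters.

\medskip

Claim 1: Each $\varphi_H$ is conjugation by an element $\delta_H$ of $\pi$.

\medskip

Take $\rho$ as in (S5). Applying \eqref{eqms} to both $H$ and $\pi$, we see that $\rho\circ\varphi_H$ and $\rho|_H$ have the same character. They are irreducible and real, so they are conjugate by a real matrix, and this matrix normalizes $\rho(H)$. The normalizer of $\rho(H)$ in $\mathrm{PGL}_2(\R)$ is discrete and contains the image of $\pi$, so it equals that image. This proves the claim.

The same argument, with $H=\pi$, shows that an automorphism fixing all $\SL_2(\C)$ characters is inner. This gives the uniqueness of $\alpha$.

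\medskip

Claim 2: For each $\gamma\in\pi$, the elements $\wh\Phi(\gamma)$ and $\gamma$ are conjugate in every finite quotient of $\pi$.

\medskip

Apply \eqref{eqms} to $\sigma=\chi\oplus\chi^{-1}$, where $\chi$ is a character of $H$ of finite order. We get
\[
\chi(\wh\Phi(h))=\chi(\delta_Hh\delta_H^{-1})^{\pm1}.
\]
No group is the union of two proper subgroups, so the sign can be chosen independent of $\chi$, and then of $h$.

Let $\kappa$ be the action of $\wh\pi$ by conjugation on $H^{\rm ab}\otimes\wh\Z$. We have shown that $\wh\Phi$ acts on this module as $\pm\kappa(\delta_H)$. Since $\wh\Phi\,\kappa(\gamma)=\kappa(\wh\Phi(\gamma))\,\wh\Phi$, it follows that
\[
\kappa(\wh\Phi(\gamma))=\kappa(\delta_H\gamma\delta_H^{-1}).
\]
By Hurwitz's theorem, the deck group $\pi/H$ acts faithfully on $H^{\rm ab}$. So $\wh\Phi(\gamma)$ and $\gamma$ are conjugate in $\pi/H$. Every finite quotient of $\pi$ factors through some $\pi/H$, and the claim is proved.

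\medskip

(Conclusion) Fix $\gamma\in\pi$, and let $h:\pi\to F_d$ be any homomorphism. The operation $h_*\Phi^\gamma$ corresponds in Theorem~\ref{thmA} to the profinite word $\wh h(\wh\Phi(\gamma))$. By Claim 2, this word is conjugate to $h(\gamma)$ under every representation over a finite field. So the element
\[
\tr\,(h_*\Phi^\gamma)(X)-\tr h(\gamma)(X)
\]
of $\mathcal O_n$ vanishes at all points over finite fields, and is zero.

Therefore $\tr\Phi(\rho)(\gamma)=\tr\rho(\gamma)$ whenever $\rho$ factors through a free group. By Proposition~\ref{propd} below or, equivalently, Proposition~\ref{propdense}\label{propd}, applied to the operations $\Phi^\gamma$ and $\gamma$, this holds for all $\rho$.

Finally, $\rho$ and $\Phi(\rho)$ have the same invariant subspaces, since inclusions of subrepresentations are intertwinings. So $\Phi$ preserves semisimplicity, and semisimple representations with the same character are isomorphic.
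\end{proof}

\end{document}
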